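\documentclass[11pt]{article}
\usepackage[sort,numbers]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\E}{E}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\bX}{\bar{\mathbb{X}}}
\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\Id}{\mathsf{E}}

\title{Optimal inference for time-varying precision matrices of high-frequency data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies inference for the spot precision matrix of a $d$-dimensional continuous martingale observed at $n$ times. The conditional independence graph is unknown and has degree $s$, and the weights of its edges may move as irregularly as a Brownian motion. We construct a polynomial-time estimator for integrated precision entries, partial correlations and betas. It is asymptotically mixed normal at the rate $\sqrt n$, with the oracle variance, whenever $s\sqrt{\log d}=o(n^{1/4})$. Volatility jumps and leverage effects of diffusion type are allowed. We show that the minimax rate is $n^{-1/2}+(s\sqrt{\log d}/n)^{2/3}$, so the square-root sparsity threshold of the i.i.d.\ theory becomes a fourth-root threshold. If the leverage effect is left unrestricted, the minimax rate is $\sqrt{s/n}$, and the same algorithm attains it.
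\vspace{3mm}

\noindent\textit{Keywords}: asymptotic mixed normality; graphical model; high-dimensions; leverage effect; minimax rate; volatility functional.
\end{abstract}

\section{Introduction}

Large covariance matrices of asset returns are now commonly estimated from high-frequency data, by thresholding \cite{WZ2010}, factor models \cite{FFX2016} or the graphical Lasso \cite{BNS2018}. The precision matrix is of particular interest because its zeros describe a conditional independence network. Koike \cite{Koike2019} obtained confidence intervals and tests for its entries by adapting the de-biased graphical Lasso of \cite{JvdG2015}. In \cite{BNS2018,Koike2019}, the matrix assumed to be sparse is the inverse of the integrated covariance matrix $\int_0^1c_tdt$, possibly after removing factors with constant loadings.

When volatility moves, however, conditional independence is a property of the \textit{spot} precision matrix $\theta_t=c_t^{-1}$, and integration destroys it. Take three assets with constant correlations $R^{13}=R^{12}R^{23}\neq0$ and volatilities $1,v_t,1$. Then $\theta^{13}_t=0$ for all $t$, but the $(1,3)$-th entry of $(\int c_tdt)^{-1}$ vanishes only if $(\int v_tdt)^2=\int v_t^2dt$, that is, only if $v$ is constant. It is thus natural to impose sparsity on $\theta_t$ and to make inference for quantities such as $\int_0^1\theta_t^{ij}dt$.

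In fixed dimension, such functionals are estimated efficiently by averaging bias-corrected local estimates; see Mykland and Zhang \cite{MZ2009}, Jacod and Rosenbaum \cite{JR2013} and \cite{AKX2020}. Regressions with a growing number of covariates are treated in \cite{CMZ2024}, and Kim, Oh and Shin \cite{KOS2022} derive convergence rates for integrated de-biased Dantzig selectors. Time-varying graphical models are studied at the local level in \cite{ZLW2010,LKL2018}. Local de-biasing faces a basic obstacle. Its remainder is the squared error of a local estimator. With $K$ observations per window and Brownian coefficients, this is of order $s(\log d)/K+K/n\geq\sqrt{s(\log d)/n}$, which is never negligible compared with $n^{-1/2}$. To our knowledge, neither a $\sqrt n$ limit theorem nor the optimal rate has been available in this setting when $d\geq n$.

The aim of this paper is to supply both. Our results are as follows.
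\begin{enumerate}[label=(\roman*)]
\item If the two nodes of interest have at most $s$ neighbors and $s\sqrt{\log d}=o(n^{1/4})$, a polynomial-time estimator satisfies a feasible central limit theorem with the oracle variance. No lower bound on the edge weights is needed, and the rest of the graph may be dense.
\item The minimax rate is $n^{-1/2}+(s\sqrt{\log d}/n)^{2/3}$, including the logarithmic factor. For i.i.d.\ data it is $n^{-1/2}+s(\log d)/n$ by Ren, Sun, Zhang and Zhou \cite{RSZZ2015}.
\item These statements allow leverage effects of diffusion type. If the coefficients may react to past prices in an arbitrary way, the minimax rate is $\sqrt{s/n}$.
\end{enumerate}

As in \cite{RSZZ2015}, we regress two nodes on all the others. We select one set of regressors for the whole period, by a criterion that is corrected for degrees of freedom in each window. The correction removes the mean of the local overfitting and leaves only its fluctuation, which averages out over the windows. The search is an exchange algorithm in the style of \cite{SSZ2010,AS2021}, and the last step is the bias correction of \cite{JR2013}. The exponent $2/3$ is familiar from quadratic functionals \cite{RLTV2008} and from the detection of sparse additive signals \cite{GI2012}.

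Section \ref{sec:main} introduces the estimator and gives its asymptotic theory. Section \ref{sec:minimax} establishes optimality, and Section \ref{sec:conc} concludes. The proofs are in the Appendix.

\section*{Notation}

We set $\ell:=\log(d\vee n)$. The Euclidean and Frobenius norms are denoted by $\|\cdot\|$, and $\Id$ is an identity matrix. $A^{j\cdot}$ is the $j$-th row of $A$, and $\mcl S_2^{++}$ is the set of $2\times2$ positive definite matrices. The model and the tuning parameters may depend on $n$, and all limits are taken as $n\to\infty$. The letters $C$ and $\kappa$ denote positive constants that do not depend on $n$.

\section{Estimator and asymptotic theory}\label{sec:main}

Let $Y$ be a $d$-dimensional continuous martingale on $(\Omega,\mcl F,(\mcl F_t)_{t\in[0,1]},P)$ with spot covariance $c_t$, observed at the times $h/n$, $h=0,\dots,n$. Let $U$ consist of the two components of interest, say $Y^1$ and $Y^2$, and let $X$ consist of the other $p=d-2$ components. We write the model in regression form:
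\begin{equation}\label{model}
dX_t=\sigma_tdW_t,\qquad dU_t=\beta_tdX_t+dZ_t,\qquad dZ_t=\varsigma_tdW'_t.
\end{equation}
Here $W$ and $W'$ are independent $(\mcl F_t)$-Wiener processes, $W'$ is two-dimensional, and the coefficients are progressively measurable. Put $\psi_t:=\varsigma_t\varsigma_t^\top$. Then the first two rows of $\theta_t=c_t^{-1}$ are $\psi_t^{-1}(\Id,\,-\beta_t)$. Our target is
\[
G:=\int_0^1g(\psi_t)dt
\]
for a $C^4$ function $g$ on $\mcl S_2^{++}$. The choice $g(x)=(x^{-1})^{12}$ gives $\int\theta^{12}_tdt$. The choice $g(x)=x^{12}/\sqrt{x^{11}x^{22}}$ gives the integrated partial correlation, and $g(x)=x^{12}/x^{22}$ gives the integrated beta of $Y^1$ on $Y^2$ controlling for $X$.

We impose the following assumptions with a fixed constant $L>1$.
\begin{enumerate}[label={\normalfont[A\arabic*]}]
\item\label{A1} The eigenvalues of $\sigma_t\sigma_t^\top$ and $\psi_t$ lie in $[L^{-1},L]$, and $\|\beta_t\|\leq L$.
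\item\label{A2} There is a non-random set $S_0$ with $|S_0|\leq s$, $s\geq1$, such that the columns of $\beta_t$ outside $S_0$ vanish for all $t$.
\item\label{A3} $\E\sup_{u\leq t\leq u+\delta}(\|\beta_t-\beta_u\|^2+\|\varsigma_t-\varsigma_u\|^2)\leq L\delta$ whenever $\delta\geq1/n$ and $[u,u+\delta]\subset[0,1]$.
\end{enumerate}
\ref{A2} says that the two nodes have at most $s$ neighbors over the period. Observed factors can be included in $X$, in which case their loadings may vary in time. \ref{A3} is the usual estimate for It\^o semimartingales with bounded characteristics, with or without jumps. It does not involve $\sigma$. In view of \ref{A1}, we modify $g$ so that it has compact support in $\mcl S_2^{++}$ without changing $G$, and we extend it by zero.

The next assumption concerns leverage. Given an integer $q\geq2$, we call the intervals $((i-1)q/n,iq/n]$ \textit{cells}. The \textit{bridges} of $W'$ are the differences between $W'$ and its linear interpolation over the cells.
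\begin{enumerate}[label={\normalfont[A\arabic*]},resume]
\item\label{A4} There are progressively measurable processes $\bar\sigma,\bar\beta,\bar\varsigma$ satisfying \ref{A1}--\ref{A2} (with the same $S_0$) such that $(W,\bar\sigma,\bar\beta,\bar\varsigma)$ is independent of the bridges of $W'$ and
\[
\E\sup_t\max_j\|\sigma_t^{j\cdot}-\bar\sigma_t^{j\cdot}\|^2+\sup_t\E\left[\|\beta_t-\bar\beta_t\|^2+\|\varsigma_t-\bar\varsigma_t\|^2\right]\leq Lq\ell/n.
\]
\end{enumerate}
\begin{rmk}
\ref{A4} is trivial if $(W,\sigma,\beta,\varsigma)$ is independent of $W'$. This already allows any dependence of the coefficients on $X$. For a suitable $L$, it remains true if the coefficients also depend, in a uniformly Lipschitz way, on a diffusion of fixed dimension with bounded Lipschitz coefficients driven by $W'$ and $W$. It suffices to replace this diffusion by its piecewise constant Euler scheme on the cells.
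\end{rmk}

\subsection{Construction}

Let $K$ be a multiple of $q$. Put $\Delta:=K/n$, $B:=n/K$, $k:=K(1-1/q)$ and $t_b:=b\Delta$. We assume that $B$ is an integer. Otherwise we drop fewer than $K$ increments, which causes an error $O(\Delta)$ that is within all the bounds below. We call $(t_b,t_{b+1}]$, $b=0,\dots,B-1$, the \textit{blocks}, and we write $\av{a_b}:=B^{-1}\sum_ba_b$.

Fix a $(q-1)\times q$ matrix $H$ whose rows are orthonormal and orthogonal to $(1,\dots,1)^\top$. For a vector process, multiply its $q$ increments in each cell by $\sqrt{n/k}\,H$, and stack the results over the cells of the $b$-th block. This gives a matrix with $k$ rows, which we denote by the corresponding blackboard letter. Thus $\XX_b$ is $k\times p$ and $\UU_b$ is $k\times2$. For $S\subset\{1,\dots,p\}$, let $\XX_{b,S}$ be the submatrix of the columns in $S$, and let $P_{b,S}$ be the orthogonal projection onto its range. Set
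\[
N_{b,S}:=\frac{k}{k-|S|}(\Id-P_{b,S}),\qquad
\hat\psi_b(S):=\UU_b^\top N_{b,S}\UU_b,\qquad
R(S):=\av{\tr\hat\psi_b(S)}.
\]

We select a set of a given size $m<p$ as follows. Start from any $S$ with $|S|=m$. Add the index that makes $R$ smallest, and then delete from the enlarged set the index that makes $R$ smallest. Repeat this exchange $\lceil m\log^2n\rceil$ times and call the result $\hat S$. The cost is polynomial in $n$ and $d$. With $\hat\psi_b:=\hat\psi_b(\hat S)$, our estimator is
\[
\hat G:=\av{g_k(\hat\psi_b)},\qquad g_k:=g-\frac{g^\sharp}{k},\qquad
g^\sharp(x):=\frac12\E\nabla^2g(x)[zz^\top-x,zz^\top-x],\quad z\sim N(0,x).
\]
For instance, $g^\sharp=3g$ where $g(x)=(x^{-1})^{12}$. Regarding $\nabla g(x)$ as a symmetric matrix, we also set
\[
V:=2\int_0^1\tr\left[(\nabla g(\psi_t)\psi_t)^2\right]dt,\qquad
\hat V:=2\av{\tr[(\nabla g(\hat\psi_b)\hat\psi_b)^2]}.
\]

\subsection{Asymptotic mixed normality}

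\begin{theorem}\label{thm:main}
There is a constant $C_0\geq1$ depending only on $L$ with the following property. Assume \ref{A1}--\ref{A4}, $m\geq C_0s$, $K\asymp(nm^2\ell)^{1/3}$ and $q^3m\ell^2=o(n)$. Set $\rho_n:=(m\sqrt\ell/n)^{2/3}$.
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\hat G-G=O_p(n^{-1/2}+q\rho_n)$ and $\hat V-V\to^p0$.
\item If $q\rho_n=o(n^{-1/2})$ and $1/V=O_p(1)$, then $\sqrt{Bk/\hat V}\,(\hat G-G)$ converges in law to $N(0,1)$.
\end{enumerate}
\end{theorem}

\begin{rmk}[Efficiency]
If $s\sqrt\ell=o(n^{1/4})$, the rate conditions can be met with $m/s\to\infty$ and $q\to\infty$ slowly, so $C_0$ need not be known. Then $Bk/n\to1$, and $V$ is the asymptotic variance of the efficient estimator of \cite{JR2013} computed from the unobservable process $Z$. For $G=\int\theta^{12}_tdt$ we have $V=\int\{\theta_t^{11}\theta_t^{22}+(\theta_t^{12})^2\}dt$, which is bounded away from zero.
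\end{rmk}

\begin{rmk}[Comparison to \cite{Koike2019}]
The two targets coincide for precision entries when $c_t$ is constant. The limit theorem in \cite{Koike2019} is simultaneous over all entries, whereas ours concerns a given pair of nodes. On the other hand, it requires constant factor loadings, bounded degree, and $o(\sqrt n)$ edges in the whole residual graph. Theorem \ref{thm:main} needs none of these. It does not assert that $\hat S\supset S_0$, only that the omitted regressors have a negligible effect.
\end{rmk}

\subsection{Unrestricted leverage}

Without \ref{A4}, the same algorithm works with a different block length.

\begin{theorem}\label{thm:lev}
Assume \ref{A1}--\ref{A3}, $m\geq C_0s$, $q=2$, $K\asymp\sqrt{nm}$ and $m\ell^2=o(n)$. Then $\hat G-G=O_p(\sqrt{m/n})$.
\end{theorem}

\section{Minimax optimality}\label{sec:minimax}

In this section $G=\int_0^1\theta^{12}_tdt$. For a class $\mcl P$ of models, we define the minimax rate by
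\[
\mathfrak R_n(\mcl P):=\inf\Big\{x>0:\inf_{\tilde G}\sup_{P\in\mcl P}P(|\tilde G-G|>x)\leq1/4\Big\},
\]
where $\tilde G$ ranges over all estimators. Let $\mcl P_{\rm all}$ be the class given by \ref{A1}--\ref{A3}. Let $\mcl P_{\rm reg}$ be the subclass satisfying \ref{A4} with $q=2$, and $\mcl P_{\rm det}\subset\mcl P_{\rm reg}$ the subclass with non-random coefficients. Finally, let $\mcl P_{\rm mov}$ consist of the models with non-random coefficients satisfying \ref{A1} and \ref{A3} in which $\beta_t$ has at most one non-zero column, whose position may depend on $t$.

\begin{theorem}\label{thm:minimax}
Assume $d\geq n$, $s\log^2d=o(n)$ and $s\leq d^\nu$ for some fixed $\nu<1/2$. Then:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\displaystyle\mathfrak R_n(\mcl P_{\rm det})\asymp\mathfrak R_n(\mcl P_{\rm reg})\asymp\frac1{\sqrt n}+\Big(\frac{s\sqrt{\log d}}{n}\Big)^{2/3}$.
\item $\mathfrak R_n(\mcl P_{\rm all})\asymp\sqrt{s/n}$.
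\item $\mathfrak R_n(\mcl P_{\rm mov})\geq\kappa\sqrt{(\log d)/n}$.
\end{enumerate}
\end{theorem}

By (a), the rate $\sqrt n$ is attainable over $\mcl P_{\rm reg}$ if and only if $s\sqrt{\log d}=O(n^{1/4})$. The lower bound holds even if every row of $\theta_t$ is sparse. Parts (b) and (c) show that \ref{A4} and \ref{A2} cannot be dropped from Theorem \ref{thm:main}. In particular, no method that lets the set of neighbors change freely over time can attain the rate $\sqrt n$.

\begin{rmk}
The lower bound in (b) holds even if $S_0$ is known. It comes from the innovation representation of filtering theory \cite{Kailath1968}. A model with a hidden exogenous coefficient is almost indistinguishable from one whose coefficient is the Kalman filter of the hidden one, and whose residual variance includes the filtering error.
\end{rmk}

\begin{rmk}\label{rmk:ito}
The least favorable coefficients in (a) are uniformly $\frac12$-H\"older, but their derivatives are not uniformly bounded. With Lipschitz coefficients, the same proof gives the lower bound $(s\sqrt{\log d}/n)^{4/5}$ (see Appendix \ref{sec:lb-a}). Hence, for the subclass of $\mcl P_{\rm reg}$ whose coefficients are It\^o semimartingales with bounded characteristics, the critical size of $s\sqrt{\log d}$ lies between $n^{1/4}$ and $n^{3/8}$. We do not determine it.
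\end{rmk}

\section{Conclusion}\label{sec:conc}

We have shown that efficient inference on a time-varying conditional independence network is possible when the dimension exceeds the sample size. We have also found the minimax rates under diffusion-type and under unrestricted leverage. Our model has no drift, price jumps, microstructure noise or asynchronicity. Including these features, and making the inference simultaneous over all pairs of nodes, are left for future research.

\appendix
\section*{Appendix: Proofs}

We often omit the block index $b$. Note that $K/2\leq k\leq K$ and $Bk\asymp n$. Under the assumptions of either Theorem \ref{thm:main} or Theorem \ref{thm:lev}, we have
\begin{equation}\label{eq:basic}
qm\ell=o(K),\qquad \ell=o(B).
\end{equation}

\section{Auxiliary results}

\begin{lemma}\label{lem:rc}
Let $M$ and $N$ be continuous martingales whose quadratic variations have densities bounded by a constant. Set $D_b:=\mathbb M_b^\top\mathbb N_b-\Delta^{-1}([M,N]_{t_{b+1}}-[M,N]_{t_b})$.
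\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\E[D_b\mid\mcl F_{t_b}]=0$ and $\|D_b\|_{L^4}\leq Ck^{-1/2}$. If the density of $[N,N]$ has mean at most $\delta$ throughout the block, then $\|D_b\|_{L^2}\leq C\delta^{1/4}k^{-1/2}$.
\item $P(\sqrt k|D_b|>x\mid\mcl F_{t_b})\leq4e^{-\kappa x^2}$ for $0\leq x\leq\sqrt{K/q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_\tau$ be the realized covariance over the block with mesh $\tau$, minus the increment of $[M,N]$. Since $H^\top H=\Id-q^{-1}\mathbf 1\mathbf 1^\top$, we have $D_b=(n/k)(Q_{1/n}-q^{-1}Q_{q/n})$. Now $Q_\tau$ is a sum of $\Delta/\tau$ martingale differences. By the Burkholder--Davis--Gundy and Schwarz inequalities, each has $L^4$-norm at most $C\tau$, and $L^2$-norm at most $C\tau\delta^{1/4}$ under the extra condition. This gives (a).

For (b) we use \cite[Lemma D.1]{Koike2019}. After rescaling time, it states that $P(|Q_\tau|>x\sqrt{\Delta\tau})\leq2e^{-\kappa x^2}$ for $0\leq x\leq\sqrt{\Delta/\tau}$, where $\kappa$ depends only on the bound for the densities. Apply it for both meshes, conditionally on an arbitrary event in $\mcl F_{t_b}$.
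\end{proof}

\begin{lemma}\label{lem:gram}
Under \ref{A1} and \eqref{eq:basic}, with probability tending to one, the eigenvalues of $\XX_{b,T}^\top\XX_{b,T}$ lie in $[(2L)^{-1},2L]$ for all $b$ and all $|T|\leq2m+1$.
\end{lemma}

\begin{proof}
For a unit vector $u$, apply Lemma \ref{lem:rc}(b) to $M=N=u^\top X$. It gives $|D_b|\leq1/(4L)$ outside an event of probability $4e^{-\kappa K/q}$. The spectral norm of a symmetric matrix of size $j$ is at most twice the maximum modulus of its quadratic form over a $\frac14$-net of size $9^j$. A union bound over at most $B(9d)^{2m+1}$ events completes the proof.
\end{proof}

We work on the event of Lemma \ref{lem:gram} from now on. Define
\begin{align*}
A^1_S&:=N_S-\Id,\qquad A^2_S:=\sum_{j\in S_0\setminus S}(N_S-N_{S\cup\{j\}})&&\text{for }|S|=m,\\
A^3_S&:=\sum_{i\in S\setminus S_0}(N_{S\setminus\{i\}}-N_S)&&\text{for }|S|=m+1.
\end{align*}
We call the pairs $(S,A^i_S)$ \textit{admissible} and write $T:=S\cup S_0$. There are at most $Cd^{m+1}$ such pairs. The matrices $N_S$, $A^2_S$ and $A^3_S$ annihilate the columns of $\XX$ indexed by $S\cap S_0$.

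\begin{lemma}\label{lem:forms}
For every admissible pair, $\tr A=0$ and
\[
A=a\Id+\XX_T\,F(\XX_T^\top\XX_T)\,\XX_T^\top.
\]
Here $a$ is non-random with $|a|\leq Cm/k$. The map $F$ is non-random, and it is bounded and Lipschitz in the spectral norm on the matrices with spectrum in $[(2L)^{-1},2L]$. In particular, $A$ has spectral norm at most $C$ and trace norm at most $Cm$. Moreover, for large $n$ and all $u$ supported on $S_0\setminus S$,
\[
\kappa\|u\|^2\leq u^\top\XX^\top N_S\XX u\leq C\|u\|^2,\qquad u^\top\XX^\top A^2_S\XX u\geq\kappa\|u\|^2.
\]
All the constants depend only on $L$.
\end{lemma}

\begin{proof}
We have $\tr N_S=k$ for every $S$, so $\tr A=0$. Put $\lambda:=k/\{(k-m)(k-m-1)\}$, $J:=S_0\setminus S$ and $J':=S\setminus S_0$. Direct computation gives $A^1_S=(m\Id-kP_S)/(k-m)$ and
\begin{align*}
A^2_S&=\frac{k}{k-m-1}\sum_{j\in J}(P_{S\cup\{j\}}-P_S)-\lambda|J|(\Id-P_S),\\
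A^3_S&=\frac{k}{k-m}\sum_{i\in J'}(P_S-P_{S\setminus\{i\}})-\lambda|J'|(\Id-P_S).
\end{align*}
The first sum equals $\mathbb O\,\mathrm{diag}(\mathbb O^\top\mathbb O)^{-1}\mathbb O^\top$ with $\mathbb O=(\Id-P_S)\XX_J$. The second has the same form, with $\mathbb O$ consisting of the columns of $\XX_S(\XX_S^\top\XX_S)^{-1}$ indexed by $J'$. In both cases $\mathbb O^\top\mathbb O$ has spectrum in $[(2L)^{-1},2L]$, being a Schur complement of the Gram matrix or a submatrix of its inverse. Thus $F$ is built from a bounded number of products, well-conditioned inverses, submatrices and diagonal parts. These operations preserve boundedness and the Lipschitz property.

Finally, with the first $\mathbb O$ we have $(\Id-P_S)\XX u=\mathbb Ou_J$. This gives the bounds for $N_S$. It also shows that the quadratic form of the first sum at $\XX u$ is at least $(2L)^{-3}\|u\|^2$, while $\lambda|J|\to0$.
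\end{proof}

\section{Proofs for Section \ref{sec:main}}

Let $\gamma_b:=\bar\beta_{t_b}^\top$ for Theorem \ref{thm:main} and $\gamma_b:=\beta_{t_b}^\top$ for Theorem \ref{thm:lev}. Let $\gamma_b^S$ be obtained from $\gamma_b$ by setting the rows in $S$ to zero. Define
\[
e_b:=\UU_b-\XX_b\gamma_b,\quad\mu_b:=\XX_b\gamma_b^S,\quad v_b:=\mu_b+e_b,\quad\tilde\psi_b:=e_b^\top e_b,\quad\omega(S):=\av{\|\gamma_b^S\|^2}.
\]
Thus $\omega(S)\leq L^2$ measures the signal omitted by $S$, and $\av{\|\mu\|^2}\leq2L\omega(S)$. The matrix $e_b$ is formed from the increments of the martingale
\begin{equation}\label{eq:Ztilde}
\tilde Z:=\int(\beta_t-\gamma_b^\top)\sigma_tdW_t+\int\varsigma_tdW'_t.
\end{equation}
On the $b$-th block, $\E\|\beta_t-\gamma_b^\top\|^2\leq C\Delta$ by \ref{A3}, \ref{A4} and \eqref{eq:basic}. For $|S|=m$ we have
\begin{equation}\label{eq:D}
\hat\psi_b(S)-\tilde\psi_b=v^\top A^1_Sv+\mu^\top\mu+\mu^\top e+e^\top\mu.
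\end{equation}
Since $\mu$ lies in the range of $P_T$, this yields
\begin{equation}\label{eq:Dcrude}
\|\hat\psi_b(S)-\tilde\psi_b\|\leq C\left(\|\mu\|^2+\|P_Te\|^2+(m/k)\|e\|^2\right).
\end{equation}

\subsection{The exchange algorithm}

Given symmetric $2\times2$ matrices $\Lambda_b$ and a number $r\geq1/n$, consider the following condition: for all admissible pairs,
\begin{equation}\label{eq:key}
\left|\av{\tr\Lambda(v^\top Av-\mu^\top A\mu)}\right|+\left|\av{\tr\Lambda\mu^\top e}\right|\leq\sqrt{r\,\omega(S)}+r.
\end{equation}

\begin{lemma}\label{lem:swap}
There is a $C_0$ depending only on $L$ such that, if $m\geq C_0s$, $n$ is large and \eqref{eq:key} holds with $\Lambda_b=\Id$, then $\omega(\hat S)\leq Cr$.
\end{lemma}

\begin{proof}
Put $R_0:=\av{\tr\tilde\psi_b}$. By \eqref{eq:D}, \eqref{eq:key} and Lemma \ref{lem:forms}, there are $\kappa_1\leq1\leq C_1$ depending only on $L$ such that, for $|S|=m$ and $|S'|=m+1$,
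\begin{gather}
\kappa_1\omega(S)-C_1r\leq R(S)-R_0\leq C_1\omega(S)+C_1r,\label{eq:E1}\\
\sum_{j\in S_0\setminus S}\{R(S)-R(S\cup\{j\})\}\geq\kappa_1\omega(S)-C_1r,\label{eq:E2}\\
\sum_{i\in S'\setminus S_0}\{R(S'\setminus\{i\})-R(S')\}\leq C_1\omega(S')+C_1r.\label{eq:E3}
\end{gather}
Call $S$ bad if $\kappa_1\omega(S)>2C_1r$, and consider an exchange starting from a bad set. By \eqref{eq:E2}, the addition lowers $R$ by at least $\kappa_1\omega(S)/(2s)$. The enlarged set satisfies $\omega(S')\leq\omega(S)$. Hence, by \eqref{eq:E3}, the deletion raises $R$ by at most $2C_1\omega(S)/(m+1-s)$. This is at most $\kappa_1\omega(S)/(4s)$ if $C_0=1+8C_1/\kappa_1$.

Therefore, by \eqref{eq:E1}, the exchange multiplies $R(S)-R_0$ by at most $1-\kappa_1/(8C_1s)$. For a bad set this quantity lies in $[1/n,2C_1L^2]$. So a set that is not bad is reached within $Cs\log n$ exchanges, and there $R-R_0\leq Cr$. An exchange never increases $R$, because the added index may be deleted again. The first inequality in \eqref{eq:E1} now gives the claim.
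\end{proof}

\subsection{Verification of \eqref{eq:key} under \ref{A4}}

In this and the next subsection, we work under the assumptions of Theorem \ref{thm:main}. Put $\eta^2:=q\ell/n$ and $\bar\psi_t:=\bar\varsigma_t\bar\varsigma_t^\top$. The choice of $K$ and \eqref{eq:basic} give
\begin{equation}\label{eq:orders}
\Delta\asymp\frac{m\sqrt{B\ell}}{n}\asymp\rho_n,\quad
\frac{m\ell}{n}+\frac{m^2}{k^2}\leq C\rho_n,\quad
m\eta^2+\frac{m\eta}{\sqrt k}\leq Cq\rho_n,\quad
\eta^2\leq C\Delta\leq C\frac mk.
\end{equation}

\begin{lemma}\label{lem:key}
There is a random variable $r=O_p(q\rho_n)$, $r\geq1/n$, such that, with probability tending to one, \eqref{eq:key} holds both for $\Lambda_b=\Id$ and for $\Lambda_b=\nabla g(\bar\psi_{t_b})$.
\end{lemma}

\begin{proof}
All the $O_p$ terms below are uniform over admissible pairs.

\textit{Step 1: an exactly Gaussian model.} Let $\mcl H$ be the completed $\sigma$-field generated by $(W,\bar\sigma,\bar\beta,\bar\varsigma)$, and let $\bar X:=\int\bar\sigma_tdW_t$. Define $\bar P_T$, $\bar A$ and $\bar\mu$ from $\bX$ in place of $\XX$. Lemmas \ref{lem:gram} and \ref{lem:forms} apply to $\bX$ as well. Let $[t]$ be the left endpoint of the cell containing $t$. Let $\bar\xi_b$ and $\bar\epsilon_b$ be the $k\times2$ matrices formed from the increments of $\int(\bar\beta_t-\gamma_b^\top)d\bar X_t$ and $\int\bar\varsigma_{[t]}dW'_t$, respectively. Put $\bar e:=\bar\xi+\bar\epsilon$ and $\bar v:=\bar\mu+\bar e$.

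The objects $\bX$, $\bar A$, $\bar\mu$, $\bar\xi$, $\Lambda$ and $\omega(S)$ are $\mcl H$-measurable. Since $H\mathbf 1=0$, the matrices $\sqrt k\,\mathbb W'_b$ are functions of the bridges. Hence they are independent standard Gaussian matrices, independent of $\mcl H$. Given $\mcl H$, the rows of the $\bar\epsilon_b$ are therefore independent with laws $N(0,\bar\psi_{u(h)}/k)$, where $u(h)$ is the left endpoint of the cell of the $h$-th row.

By the It\^o isometry, \ref{A3} and \ref{A4},
\begin{equation}\label{eq:approx}
\E\av{\|\bar\xi\|^2}\leq C\Delta,\qquad\E\av{\|e-\bar e\|^2}\leq Cm\eta^2,\qquad\E\av{\|e-\bar\epsilon\|^2}\leq C\Delta.
\end{equation}
The second bound uses $\|(\bar\beta_t-\gamma_b^\top)(\sigma_t-\bar\sigma_t)\|^2\leq Cs\max_j\|\sigma^{j\cdot}_t-\bar\sigma^{j\cdot}_t\|^2$. Next, fix $x>0$. Outside an event of probability $L/x^2$, each $(X^j-\bar X^j)/(x\eta)$ coincides with a martingale whose quadratic variation has density at most one. Lemma \ref{lem:rc}(b) and a union bound over $(b,j)$ then show that
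\[
\zeta:=\max_b\max_{|T|\leq2m+1}\|\XX_{b,T}-\bX_{b,T}\|=O_p(\sqrt m\,\eta).
\]

\textit{Step 2: bounds in the Gaussian model.} We condition on $\mcl H$ and use two standard facts for a standard Gaussian vector $z$ \cite[Theorems 5.2.2 and 6.2.1]{Vershynin2018}. With probability at least $1-2e^{-t}$, a $1$-Lipschitz function of $z$ is within $C\sqrt t$ of its mean. With the same probability, $z^\top Qz$ is within $C(\|Q\|\sqrt t+\|Q\|_{\rm op}t)$ of its mean. We take $t=Cm\ell$ and a union bound over admissible pairs. With probability tending to one, we obtain
\begin{gather}
\av{\|\bar P_T\bar\epsilon\|^j}^{1/j}\leq C\big(\sqrt{m/k}+B^{-1/j}\sqrt{m\ell/k}\big),\qquad j=2,4,\label{eq:proj}\\
|\av{\tr\Lambda(\bar\mu+\bar\xi)^\top\bar A\bar\epsilon}|+|\av{\tr\Lambda\bar\mu^\top\bar\epsilon}|\leq C\sqrt{\{\omega(S)+\av{\|\bar\xi\|^2}\}m\ell/n},\nonumber\\
\big|\av{\tr\Lambda\bar\epsilon^\top\bar A\bar\epsilon}-\E[\av{\tr\Lambda\bar\epsilon^\top\bar A\bar\epsilon}\mid\mcl H]\big|\leq C(m\sqrt{B\ell}+m\ell)/n.\nonumber
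\end{gather}
In the last line we used $\|\bar A\|^2\leq Cm$. Because $\tr\bar A=0$, the conditional mean equals
\[
\Big\langle\frac1k\sum_h\bar A^{hh}\tr\Lambda\big\{(\psi_{u(h)}-\psi_{t_b})+(\bar\psi_{u(h)}-\psi_{u(h)})\big\}\Big\rangle.
\]
For the first difference we use $\sum_h|\bar A^{hh}|\leq Cm$ and \ref{A3}. For the second we use $\sum_h(\bar A^{hh})^2\leq Cm$, the Schwarz inequality and \ref{A4}. The conditional mean is thus $O_p(m\sqrt\Delta/k+\eta\sqrt{m/k})=O_p(q\rho_n)$.

The remaining terms $\bar\mu^\top\bar A\bar\xi$, $\bar\xi^\top\bar A\bar\xi$ and $\bar\mu^\top\bar\xi$ are bounded by the Schwarz inequality and \eqref{eq:approx}. In view of \eqref{eq:orders}, we have proved \eqref{eq:key} with $(\bar A,\bar\mu,\bar e,\bar v)$ in place of $(A,\mu,e,v)$.

\textit{Step 3: removing the bars.} Let $(w,\bar w)$ be $(v,\bar v)$ or $(\mu,\bar\mu)$, and put $\delta:=\zeta\|\bar w\|+\|w-\bar w\|$. We have $\|\XX_T^\top w-\bX_T^\top\bar w\|\leq C\delta$ and $\|\bX_T^\top\bar w\|\leq C\|\bar P_T\bar w\|$. The two Gram matrices differ by at most $C\zeta$. Hence the representation in Lemma \ref{lem:forms} gives
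\[
\|w^\top Aw-\bar w^\top\bar A\bar w\|\leq C\delta\big(\delta+\|\bar P_T\bar w\|+(m/k)\|\bar w\|\big).
\]
We have $\av{\|\bar w\|^2}=O_p(1)$ and $\|\mu-\bar\mu\|\leq\zeta\|\gamma^S\|$, so $\av{\delta^2}=O_p(m\eta^2)$ by \eqref{eq:approx}. Also, $\av{\|\bar P_T\bar w\|^2}\leq C\omega(S)+O_p(m/k)$ by \eqref{eq:approx} and \eqref{eq:proj}. The average of the last display is therefore at most
\[
O_p(\sqrt m\,\eta)\sqrt{\omega(S)}+O_p(m\eta^2+m\eta/\sqrt k).
\]
Similarly, $\av{\|\mu^\top e-\bar\mu^\top\bar e\|}\leq\av{\|\mu-\bar\mu\|\|e\|+\|\bar\mu\|\|e-\bar e\|}\leq O_p(\sqrt m\,\eta)\sqrt{\omega(S)}$. Now \eqref{eq:orders} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\Lambda_b:=\nabla g(\bar\psi_{t_b})$. Let $\psi_b^*$ and $\bar\psi_b^*$ be the averages of $\psi_t$ and $\bar\psi_t$ over the $b$-th block. By \eqref{eq:Ztilde} and Lemma \ref{lem:rc}(a),
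\begin{equation}\label{eq:decomp}
\tilde\psi_b=\psi_b^*+\chi_b+M_b,\qquad\E[M_b\mid\mcl F_{t_b}]=0,\qquad\|M_b\|_{L^4}\leq Ck^{-1/2}.
\end{equation}
Here $\chi_b$ is the block average of $(\beta_t-\gamma_b^\top)\sigma_t\sigma_t^\top(\beta_t^\top-\gamma_b)$. It is bounded and $\E\|\chi_b\|\leq C\Delta$. Taylor's formula and \ref{A3} give
\begin{equation}\label{eq:riemann}
\av{g(\psi_b^*)}-G=O_p(\Delta).
\end{equation}

\textit{Step 1: comparison with the oracle.} Take $S=\hat S$ and put $D_b:=\hat\psi_b-\tilde\psi_b$. Lemmas \ref{lem:swap} and \ref{lem:key} give $\omega(\hat S)=O_p(q\rho_n)$. By \eqref{eq:D} and \eqref{eq:key}, it follows that $\av{\tr\Lambda D}=O_p(q\rho_n)$.

Next, $\|P_Te\|\leq C\|\XX_T^\top e\|\leq C(\|\bar P_T\bar\epsilon\|+\zeta\|\bar\epsilon\|+\|e-\bar\epsilon\|)$. So \eqref{eq:Dcrude} gives $\|D_b\|\leq C(x_b+y_b)$, where
\[
x_b:=\|\mu\|^2+\zeta^2\|\bar\epsilon\|^2+\|e-\bar\epsilon\|^2,\qquad y_b:=\|\bar P_T\bar\epsilon\|^2+(m/k)\|\bar\epsilon\|^2.
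\]
By \eqref{eq:approx} and \eqref{eq:proj}, $\av{x_b}=O_p(q\rho_n)$ and $\av{y_b^2}=O_p(m^2/k^2+m^2\ell^2/(nk))=O_p(\rho_n)$. Put $\tau_b:=\|\tilde\psi_b-\bar\psi_{t_b}\|+1/k$. Then $\av{\tau_b^2}=O_p(1/k+\Delta)$ by \eqref{eq:decomp}. The first two derivatives of $g_k$ are bounded, so
\[
|g_k(\hat\psi_b)-g_k(\tilde\psi_b)-\tr\Lambda_bD_b|\leq C\|D_b\|\min\{1,\|D_b\|+\tau_b\}\leq C(x_b+y_b^2+y_b\tau_b).
\]
The last inequality is seen by separating the cases $x_b\geq y_b$ and $x_b<y_b$. By the Schwarz inequality,
\[
\av{y_b\tau_b}=O_p\Big(\rho_n+\frac{m}{k^{3/2}}+\frac{m\ell}{k\sqrt n}\Big)=O_p(\rho_n)+o_p(n^{-1/2}),
\]
since $k^{3/2}\asymp m\sqrt{n\ell}$ and $m\ell=o(k)$. We conclude that
\begin{equation}\label{eq:step1}
\hat G-\av{g_k(\tilde\psi_b)}=O_p(q\rho_n)+o_p(n^{-1/2}).
\end{equation}

\textit{Step 2: expansion of the oracle.} Set $\bar M_b:=\bar\varsigma_{t_b}({\mathbb W'_b}^\top\mathbb W'_b-\Id)\bar\varsigma_{t_b}^\top$. Given $\mcl H$, these are independent centered Wishart matrices. On the $b$-th block, the quadratic variation of $\tilde Z-\bar\varsigma_{t_b}W'$ has a bounded density with mean at most $C\Delta$. Hence Lemma \ref{lem:rc}(a) and bilinearity give
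\[
\E[M_b-\bar M_b\mid\mcl F_{t_b}]=0,\qquad\|M_b-\bar M_b\|_{L^2}\leq C\Delta^{1/4}k^{-1/2}.
\]
By \eqref{eq:decomp} and Taylor's formula,
\[
g_k(\tilde\psi_b)=g(\psi_b^*)+\tr\nabla g(\psi_b^*)M_b+\Big\{\frac12\nabla^2g(\psi_b^*)[M_b,M_b]-\frac{g^\sharp(\tilde\psi_b)}k\Big\}+O(\|\chi_b\|+\|M_b\|^3).
\]
Note that $K^3/n\to\infty$, so $k^{-3/2}+\Delta^{1/4}/k=o(n^{-1/2})$. In the braces, we replace $M_b$ by $\bar M_b$, and both $\psi_b^*$ and $\tilde\psi_b$ by $\bar\psi_{t_b}$. The $L^1$-error is at most $C(\Delta^{1/4}/k+k^{-3/2})$. By the definition of $g^\sharp$, the resulting variables are centered and independent given $\mcl H$. Their average is therefore $O_p(k^{-1}B^{-1/2})=o_p(n^{-1/2})$.

For the linear term, we write
\begin{align*}
\nabla g(\psi_b^*)M_b-\Lambda_b\bar M_b
&=\Lambda_b(M_b-\bar M_b)+\{\nabla g(\psi_b^*)-\Lambda_b\}(M_b-\bar M_b)\\
&\quad+\{\nabla g(\psi_b^*)-\nabla g(\bar\psi_b^*)\}\bar M_b+\{\nabla g(\bar\psi_b^*)-\Lambda_b\}\bar M_b.
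\end{align*}
The first terms are martingale differences, so their average is $O_p(\Delta^{1/4}/\sqrt n)$. By the Schwarz inequality, the second and third have $L^1$-norms at most $C\Delta^{3/4}/\sqrt k$ and $C\eta/\sqrt k$, respectively. The fourth terms are centered and independent given $\mcl H$, so their average is $O_p(\sqrt{\Delta/n})$. All four bounds are $o(n^{-1/2})$. Combining this with \eqref{eq:riemann} and \eqref{eq:step1}, we obtain
\begin{equation}\label{eq:linear}
\hat G-G=\av{\tr\Lambda_b\bar M_b}+O_p(q\rho_n)+o_p(n^{-1/2}).
\end{equation}

\textit{Step 3: conclusion.} Given $\mcl H$, the variables $\tr\Lambda_b\bar M_b$ are independent and centered, with fourth moments at most $Ck^{-2}$. Their average has conditional variance $\bar V/(Bk)$, where $\bar V:=2\av{\tr[(\Lambda_b\bar\psi_{t_b})^2]}$. This proves the rate in (a). Step 1 shows that $\av{\|\hat\psi_b-\bar\psi_{t_b}\|}\to^p0$. Since $x\mapsto\tr[(\nabla g(x)x)^2]$ is Lipschitz, both $\hat V-\bar V$ and $\bar V-V$ tend to zero in probability. Part (b) now follows from \eqref{eq:linear} and Lyapunov's theorem applied conditionally on $\mcl H$, because the Lyapunov ratio is at most $C/(B\bar V^2)$.\qed

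\subsection{Proof of Theorem \ref{thm:lev}}

Here $\Delta\asymp m/k\asymp\sqrt{m/n}$. Fix a column $j$ of $\XX_b$ and a column $i$ of $\mathbb Z_b$, and let $z_b$ be $k$ times their squared inner product. Since $[X,Z]=0$, Lemma \ref{lem:rc}(b) gives $\E[e^{\kappa(z_b\wedge K/2)}\mid\mcl F_{t_b}]\leq5$ for some $\kappa>0$. It also gives $\max_{b,i,j}z_b\leq K/2$ with probability tending to one. By the exponential Markov inequality and a union bound, $\max_{i,j}\av{z_b}\leq C(1+\ell/B)\leq C$ with probability tending to one.

Now $\|P_T\mathbb Z\|^2\leq2L\|\XX_T^\top\mathbb Z\|^2$ and $\E\av{\|e-\mathbb Z\|^2}\leq C\Delta$. With $y_b:=\|P_Te\|^2+(m/k)\|e\|^2$, we therefore have
\[
\max_{|T|\leq2m+1}\av{y_b}=O_p(m/k+\Delta)=O_p(\sqrt{m/n}).
\]
By Lemma \ref{lem:forms}, $\|v^\top Av-\mu^\top A\mu\|+\|\mu^\top e\|\leq C(\|\mu\|\sqrt{y_b}+y_b)$. Thus \eqref{eq:key} holds with $\Lambda_b=\Id$ and $r=O_p(\sqrt{m/n})$. Lemma \ref{lem:swap} and \eqref{eq:Dcrude} then give $\av{\|\hat\psi_b-\tilde\psi_b\|}=O_p(\sqrt{m/n})$.

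Finally, \eqref{eq:decomp} and \eqref{eq:riemann} do not depend on \ref{A4} for the present choice of $\gamma_b$, and
\[
g_k(\tilde\psi_b)=g(\psi_b^*)+\tr\nabla g(\psi_{t_b})M_b+O\big(\|\chi_b\|+\|M_b\|^2+\|\psi_b^*-\psi_{t_b}\|^2+1/k\big).
\]
The second terms are martingale differences. Hence $\av{g_k(\tilde\psi_b)}-G=O_p(n^{-1/2}+\Delta+1/k)$. Since $g_k$ is Lipschitz, the theorem follows.\qed

\section{Proofs for Section \ref{sec:minimax}}

Theorems \ref{thm:main} and \ref{thm:lev} hold along every sequence of models, and hence uniformly over the classes. With $q=2$ and $m=\lceil C_0s\rceil$, they give the upper bounds in (a) and (b).

For the lower bounds, $X$ is a standard Wiener process and we specify a scalar process $dU^\circ_t=\beta_t^\top dX_t+\sqrt{\psi^\circ_t}\,dW^\circ_t$ with $\beta_t\in\mathbb R^p$. Let $W^{\circ\circ}$ be a further independent Wiener process, and set $U:=(U^\circ+W^{\circ\circ},U^\circ-W^{\circ\circ})^\top/\sqrt2$. Then
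\[
G=\frac12\int_0^1(1/\psi^\circ_t-1)dt.
\]
We denote the increments of $X$ and $U^\circ$, multiplied by $\sqrt n$, by $x_h$ and $y_h$.

We use Le Cam's argument in the following form. Suppose that two mixtures of models in $\mcl P$ give observation laws within total variation distance $1/8$. Suppose also that $G=0$ under the first mixture, and that $|G|>2x$ with probability at least $7/8$ under the second. Then $\mathfrak R_n(\mcl P)\geq x$. Comparing $\psi^\circ=1$ with $\psi^\circ=1-\kappa/\sqrt n$ for $\beta=0$ gives the term $n^{-1/2}$.

Below, $\ell=\log d$ and $\kappa$ is a sufficiently small constant. Given $K=o(n)$, we put $\Delta:=K/n$ and $B:=\lfloor n/K\rfloor$. Let $\phi(t)$ be the distance from $t/\Delta$ to $\mathbb Z$ for $t\leq B\Delta$, and let $\phi(t):=0$ afterwards.

\subsection{Proof of the lower bounds in (a) and (c)}\label{sec:lb-a}

Let $K:=\lceil(ns^2\ell)^{1/3}\rceil$ and $a^2:=\kappa\Delta/s$. The first model has $\beta=0$ and $\psi^\circ=1$. For the second mixture, draw a uniformly random set $S$ of size $s$ and independent signs $\varepsilon_{b,j}$. On the $b$-th block, set
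\[
\beta_t^j:=a\phi(t)\varepsilon_{b,j}1_{\{j\in S\}},\qquad\psi^\circ_t:=1-\|\beta_t\|^2.
\]
Since $\|\beta_t-\beta_u\|^2\leq sa^2\min\{1,|t-u|^2/\Delta^2\}\leq\kappa|t-u|$, each realization belongs to $\mcl P_{\rm det}$. Every node has degree at most $s+1$. Moreover, $G\geq\frac12\int\|\beta_t\|^2dt\asymp\Delta\asymp(s\sqrt\ell/n)^{2/3}$.

Given $\beta$, the vectors $(y_h,x_h)$ are independent Gaussian with identity covariance, except that $\E[y_hx_h]$ equals the average $\beta_{(h)}$ of $\beta_t$ over the $h$-th sampling interval. For small symmetric matrices $E$ and $E'$, the likelihood ratios of $N(0,\Id+E)$ and $N(0,\Id+E')$ with respect to $N(0,\Id)$ have inner product $\det(\Id-EE')^{-1/2}$. Hence, with an independent copy $\beta'$ and $u_h:=\beta_{(h)}^\top\beta'_{(h)}$, the $\chi^2$-divergence satisfies
\begin{equation}\label{eq:chi}
1+\chi^2=\E\prod_h(1-u_h)^{-1}\leq\E\exp\sum_h(u_h+u_h^2).
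\end{equation}

Condition on $S$ and $S'$, and let $N:=|S\cap S'|$. The contribution of a block to the exponent is at most $\lambda\Sigma+Ka^4\Sigma^2$. Here $\lambda\in[0,Ka^2]$ is non-random and $\Sigma$ is a sum of $N$ independent signs. With an independent $z\sim N(0,1)$,
\[
\E e^{\lambda\Sigma+Ka^4\Sigma^2}=\E e^{(\lambda+\sqrt{2Ka^4}z)\Sigma}\leq\E e^{N\lambda^2+2NKa^4z^2}\leq e^{5NK^2a^4},
\]
because $sKa^4\leq Cs\ell/n\to0$. The blocks are independent, and $5BK^2a^4\leq40\kappa^2\ell$. The hypergeometric variable $N$ is dominated in the convex order by a bin$(s,s/p)$ variable. Therefore
\[
1+\chi^2\leq\exp\{s^2d^{40\kappa^2}/p\}\to1
\]
if $40\kappa^2<1-2\nu$. This proves (a). For Remark \ref{rmk:ito}, take $K\asymp(n^3s^2\ell)^{1/5}$ and $a^2=\kappa\Delta^2/s$ instead. Then $\beta$ is Lipschitz, and $BK^2a^4\leq C\kappa^2\ell$ still holds.

For (c), take $s=1$, $K:=\lceil\sqrt{n\ell}\rceil$ and $a^2:=\kappa\Delta$, and redraw the singleton $S$ independently in each block. A block contributes to \eqref{eq:chi} only if $S=S'$, and then by at most $2Ka^2\leq8\kappa\ell$. Since $B\leq\sqrt d$, we get $1+\chi^2\leq(1+d^{8\kappa}/p)^B\to1$. As $G\asymp\Delta\asymp\sqrt{\ell/n}$, the claim follows.\qed

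\subsection{Proof of the lower bound in (b)}

Only the first $s$ regressors are used, so we regard $x_h$ as $s$-dimensional. Let $K:=\lceil\sqrt{ns}\rceil$, $a^2:=\kappa/K$ and $\phi_h:=\phi((h-1)/n)$. Then $sa^2\leq\kappa\Delta$ and $sa^4\leq\kappa^2/n$. The coefficients will be constant on each sampling interval.

In the first model, $\psi^\circ=1$ and $\beta=\phi_hw_b$ on the $h$-th interval, where $b$ is the current block. The $w_b\sim N(0,a^2\Id)$ are independent of each other and of the Wiener processes. Let $f_h$ and $\Pi_h$ be the conditional mean and covariance of $w_b$ given the earlier observations. They start from $0$ and $a^2\Id$ in each block and satisfy
\[
\Pi_{h+1}^{-1}=\Pi_h^{-1}+\phi_h^2x_hx_h^\top,\qquad f_{h+1}=f_h+\phi_h\Pi_{h+1}x_h(y_h-\phi_hx_h^\top f_h).
\]
Given the past and $x_h$, the variable $y_h$ is normal with mean $\phi_hx_h^\top f_h$ and variance $1+\phi_h^2x_h^\top\Pi_hx_h$.

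In the second model, let $f_h$ and $\Pi_h$ be the same functions of the past observations. On the $h$-th interval, set
\[
\beta:=\phi_hf_h,\qquad\psi^\circ:=1+\phi_h^2\tr\Pi_h.
\]
These coefficients are adapted. For $u,u'\geq1$, the Kullback--Leibler divergence between $N(0,u)$ and $N(0,u')$ is at most $(u-u')^2/2$. By the chain rule, the divergence between the two observation laws is at most
\[
\frac12\sum_h\E(x_h^\top\Pi_hx_h-\tr\Pi_h)^2\leq nsa^4\leq\kappa^2.
\]

We next check \ref{A3}. In the second model, $f_h$ is a martingale within each block, and
\[
\E\|f_{h+1}-f_h\|^2\leq2sa^4\leq2\kappa^2/n,\qquad0\leq\tr\Pi_h-\tr\Pi_{h+1}\leq a^4\|x_h\|^2,\qquad\tr\Pi_h\leq\kappa\Delta.
\]
In both models, the expected maximum of $\|\beta\|^2$ over a block is at most $C\kappa\Delta$, by Doob's inequality for the second model. Also, $|\phi_{h+1}-\phi_h|\leq1/K$, and $\phi$ vanishes at the ends of the blocks. Over $j\leq K$ sampling intervals, the expected squared oscillation of $\beta$ and $\psi^\circ$ is therefore at most $C\kappa\{j/n+(j/K)^2\Delta\}\leq C\kappa j/n$. Over longer stretches, we sum the blockwise maxima. Thus \ref{A3} holds for small $\kappa$.

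To enforce \ref{A1}, we project the process $\beta$ so constructed onto the unit ball, keeping the processes $w_b$, $f_h$, $\Pi_h$ and the Wiener processes fixed. This preserves \ref{A3}. It changes the observations with probability at most $B\cdot C\kappa\Delta\leq C\kappa$. Both models now belong to $\mcl P_{\rm all}$, and their total variation distance is at most $C\kappa$.

Finally, $G=0$ in the first model. In the second, $\tr\Pi_h\geq sa^2-a^4\sum_{h'}\|x_{h'}\|^2$, where the sum runs over the current block. The subtracted term has mean $\kappa sa^2$, while $n^{-1}\sum_h\phi_h^2\to1/12$. By Markov's inequality, $\int(\psi^\circ_t-1)dt\geq sa^2/24$ with probability at least $1-C\kappa$. On this event, $|G|\geq sa^2/96\asymp\sqrt{s/n}$. This completes the proof.\qed

\end{document}
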